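# Stable commutator length is rational in closed surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable commutator length in the fundamental group of a closed orientable hyperbolic surface is piecewise rational linear and exactly computable, and that every null-homologous rational chain has an extremal surface. We also prove that the relative Gromov seminorm of such a surface is rational on rational classes. It follows that scl is rational in all cocompact Fuchsian groups and all closed Seifert fibred 3-manifold groups. The main new tool is a Fatou theorem for bounded 2-cocycles of least norm in their class.

## 1. Introduction

Let $S$ be a closed oriented hyperbolic surface of genus $g\ge2$, and let $G=\pi_1S$. Stable commutator length is a norm on the space $B_1^H(G)$ of null-homologous real 1-chains modulo conjugation and homogeneity [C1, CF]. An element of this space can be written as $\sum w_i\gamma_i$, where the $\gamma_i$ are primitive oriented closed geodesics with distinct images. For rational $w_i$,
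$$\operatorname{scl}\Big(\sum w_i\gamma_i\Big)=\inf\frac{-\chi^-(\Sigma)}{2n}.$$
The infimum is over compact oriented surfaces $\Sigma\to S$ whose boundary maps to the $\gamma_i$ with total degrees $nw_i$. Here $\chi^-$ is the Euler characteristic with spheres and discs discarded. A surface attaining the infimum is *extremal*.

### Previous results

Calegari [C2] proved that in free groups scl is piecewise rational linear and computable, and that extremal surfaces exist. Chen [Ch] extended rationality to a class of graphs of groups that includes the Baumslag–Solitar groups. Rationality fails in some finitely presented groups [Zh].

For closed surface groups, rationality and computability have remained open; see the introductions of [Ch, FM, M1]. The best results were the following.

* If a rational chain does not fill $S$, its scl is rational and computable, and it has an extremal surface. This is due to Calegari [C1, Example 4.51], with a second proof by Forester and Malestein [FM].
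* Every null-homologous rational chain rationally bounds an immersed surface [C3]. Such a surface is optimal within its relative homology class ([C3] and [M1, Theorem E]), but it need not compute scl.

Marchand [M1, M2] proposed approaching the problem through the *relative Gromov seminorm*, in which the relative homology class is fixed. He showed that this seminorm is dual to bounded cohomology.

### New results

**Theorem A.** *Let $G$ be the fundamental group of a closed oriented surface of genus at least two.*

1. *The unit ball of scl meets every finite-dimensional rational subspace of $B_1^H(G)$ in a finite-sided rational polyhedron. In particular, $\operatorname{scl}(h)\in\mathbb Q$ for all $h\in[G,G]$.*
2. *Every nonzero rational element of $B_1^H(G)$ has an extremal surface.*
3. *There is an algorithm that computes the scl of a given rational chain exactly and produces an extremal surface.*

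**Theorem B.** *For every finite collection of loops $\gamma$ in $S$, the relative Gromov seminorm takes rational values on $H_2(S,\gamma;\mathbb Q)$.*

**Corollary C.** *Every element of the commutator subgroup has rational scl in each of the following groups:*

1. *a group containing a closed hyperbolic surface group with finite index, such as a cocompact Fuchsian group or a closed nonorientable hyperbolic surface group;*
2. *the fundamental group of a closed Seifert fibred 3-manifold.*

We give no bound on the running time of the algorithm. Theorem B does not assert polyhedrality of the relative seminorm.

### Idea of the proof

Computing scl is an infinite linear program whose variables are triangles. It reduces to a finite program if, in nearly extremal surfaces, almost everything lies within a fixed distance of the boundary.

The dual program has an optimal solution $c$. This is a 2-cocycle with $|c|\le1$ that is close to $1$ on most triangles of a nearly extremal surface. We show that $c$ has limits at almost every triple of points on the circle at infinity.

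From a point deep inside a surface, one can travel towards the boundary in any three prescribed directions. If deep points were common, the boundary values of $c$ would therefore be $\pm$ the orientation cocycle. But that cocycle is nonzero on $[S]$, whereas a cocycle dual to scl vanishes on $[S]$.

## 2. The linear program and its dual

### 2.1. The relative seminorm

Let $\gamma:\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_s\to S$ be a collection of oriented loops. The space $H=H_2(S,\gamma;\mathbb R)$ is the homology of the mapping cylinder of $\gamma$ relative to $\Lambda$. Its $\ell^1$-seminorm $\|\cdot\|$ is the relative Gromov seminorm. There is an exact sequence
$$0\to\mathbb R[S]\to H\xrightarrow{\ \partial\ }\mathbb R^s\to H_1(S;\mathbb R).$$

An *admissible surface* is a compact oriented surface $\Sigma$, possibly disconnected, with maps $f:\Sigma\to S$ and $\partial f:\partial\Sigma\to\Lambda$ such that $f|_{\partial\Sigma}=\gamma\circ\partial f$. It represents a class in $H$. By [M1, §2], for rational $\alpha$ we have
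$$\|\alpha\|=\inf\{-2\chi^-(\Sigma)/n:\ \Sigma\text{ represents }n\alpha,\ n\ge1\}.\tag{1}$$
Consequently, for null-homologous chains with rational coefficients, and then with real coefficients by continuity,
$$4\operatorname{scl}\Big(\sum w_i\gamma_i\Big)=\inf\{\|\alpha\|:\partial\alpha=w\}.\tag{2}$$

Until §5.3, the $\gamma_i$ are primitive closed geodesics with distinct images. Let $H^+$ be the cone of classes $\alpha$ for which all coordinates of $\partial\alpha$ are nonnegative. Any given class lies in $H^+$ after reorienting some of the circles. Rational points are dense in $H^+$.

Call an admissible surface *reduced* if:

* it has no sphere components;
* $\partial f$ is an orientation-preserving covering of a circle on each boundary component;
* every simple closed curve with null-homotopic image bounds a disc.

A reduced surface has no disc components, so $\chi^-=\chi$.

**Lemma 2.1.** *For rational $\alpha\in H^+$, there are reduced surfaces $\Sigma_j$ representing $n_j\alpha$ such that*
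$$-2\chi(\Sigma_j)/n_j\to\|\alpha\|,\qquad \#\pi_0(\partial\Sigma_j)/n_j\to0.$$

*Proof.* This is a standard argument; compare [C1, Chapter 2] and [M1, §2]. Start with a surface nearly attaining (1). Cap the boundary components of degree zero by discs mapping through $\Lambda$. The remaining boundary components are essential.

By residual finiteness, there is a finite cover, of the same degree over all components, whose number of boundary components is arbitrarily small compared with its degree. In this cover, join the boundary components over each $\Lambda_i$ into one, using 1-handles that map to points of $\Lambda_i$. Each handle adds at most one to $-\chi^-$.

All boundary degrees are now nonnegative. Cap those that are zero and homotope the others to coverings. Finally, compress essential simple closed curves with null-homotopic image, and discard spheres. These last operations preserve the class and do not increase $-\chi^-$. ∎

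### 2.2. A complex of triangles

Choose a rose $Y\subset S$ with $2g$ petals and vertex $o$, whose complement is an open disc. Arrange that $\gamma$ avoids $o$ and is transverse to $Y$. Choose $o^*\in S\setminus Y$. The preimage $\widetilde Y$ in the hyperbolic plane $\mathbb H$ is a Cayley graph of $G$. It cuts $\mathbb H$ into *tiles*, whose common diameter we denote by $D$.

The finite set $Q=\gamma^{-1}(Y)\sqcup\{o,o^*\}$ maps to $S$. Put
$$X=Q\times_S\mathbb H,$$
and let $p:X\to\mathbb H$ be the projection. Then $X$ is a free $G$-set with finitely many orbits.

Let $EX$ be the full simplex on $X$, and let $K=EX/G$. Since $G$ is torsion-free, it acts freely on $EX$. The space $\Lambda\times_S\mathbb H$ is a disjoint union of lines subdivided by points of $X$, so it is a subcomplex of $EX$. Thus $\Lambda$ is a subcomplex of $K$, and $\gamma$ extends to a homotopy equivalence $K\to S$. We identify $H$ with $H_2(K,\Lambda;\mathbb R)$.

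A cellular 2-cocycle on $K$ is an alternating $G$-invariant function $c:X^3\to\mathbb R$ satisfying
$$c(x_1,x_2,x_3)=c(x_1,x_2,y)+c(x_2,x_3,y)+c(x_3,x_1,y).\tag{3}$$
Since $\Lambda$ is one-dimensional, $c$ can be evaluated on $H$. Let $\mathcal Z$ be the set of cocycles with $|c|\le1$. It is compact in the topology of pointwise convergence. Set
$$\mu(c)=\inf\{\|c-\delta b\|_\infty:\ b\text{ a bounded 1-cochain on }K\}.$$

For example, let $A$ be the signed area of geodesic triangles in $\mathbb H\cup\partial\mathbb H$, divided by $\pi$. On $\partial\mathbb H$ it is the orientation cocycle $\operatorname{Or}$. We have $p^*A\in\mathcal Z$ and
$$(p^*A)([S])=V,\qquad\text{where } V:=4g-4.$$

For $\alpha\in H$, let $\Phi(\alpha)$ be the infimum of the $\ell^1$-norms of cellular relative cycles in $(K,\Lambda)$ representing $\alpha$. By the Hahn–Banach theorem,
$$\Phi(\alpha)=\max_{c\in\mathcal Z}c(\alpha).\tag{4}$$

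For an integer $R\ge0$, define $\Phi_R(\alpha)\in[\Phi(\alpha),\infty]$ by the same infimum, using only triangles whose vertices project to a set of diameter at most $(2R+1)D$ in $\mathbb H$. There are finitely many such triangles in $K$. Hence $\Phi_R$ is the value of a finite linear program with rational coefficients.

### 2.3. Weight and slack

A *labelled surface* is a compact oriented surface $P$ with a map $f:P\to S$ and a finite set of vertices meeting every boundary component. Each vertex $v$ is labelled by an element of $Q$ lying over $f(v)$.

Each vertex of the cover $P\times_S\mathbb H$ then determines a point of $X$. Extend this assignment to an equivariant map to $EX$ that is affine on boundary edges. The resulting map $P\to K$ is well defined up to homotopy rel boundary. So every cocycle $c$ has a value $c(P)$, and this value is additive under cutting. If $P$ is triangulated with labelled vertices, $c(P)$ is the sum of $c$ over the triangles.

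Let $e(P)$ be the number of boundary edges. Define the *weight* and the *slack* of $P$ by
$$|P|=e(P)-2\chi(P),\qquad \sigma_c(P)=|P|-c(P).$$
A *monogon* is a disc with one boundary edge, and a *bigon* is a disc with two.

**Lemma 2.2.** *Let $c\in\mathcal Z$.*

(a) *If $P$ is connected and is neither a sphere nor a monogon, then $\sigma_c(P)\ge0$.*

(b) *Cut $P$ along an embedded graph with labelled, non-isolated vertices, $I$ of which are interior to $P$. The pieces $P_j$ satisfy*
$$\sum|P_j|=|P|+2I,\qquad \sum\sigma_c(P_j)=\sigma_c(P)+2I.$$

*Proof.* (a) A bigon has $c(P)=|P|=0$. Any other such $P$ with boundary has a triangulation using exactly its boundary vertices, and this has $|P|$ triangles. If $P$ is closed, a connected $k$-fold cover has a one-vertex triangulation with $k|P|+2$ triangles. So $k\,c(P)\le k|P|+2$ for every $k$.

(b) If we cut along $E$ edges, then $\sum e(P_j)=e(P)+2E$ and $\sum\chi(P_j)=\chi(P)+E-I$. ∎

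Let $m_i$ be the number of edges of $\Lambda_i$. For $\partial\alpha=w$, put $m(\alpha)=m(w)=\sum m_iw_i$. A reduced surface $\Sigma$ representing $n\alpha$ is labelled by pulling back the vertices of $\Lambda$ to $\partial\Sigma$. It satisfies $e(\Sigma)=n\,m(\alpha)$ and $c(\Sigma)=n\,c(\alpha)$.

**Lemma 2.3.** *Let $a$ be an integral cellular relative cycle representing $\alpha\in H^+$. Then $\alpha$ is represented by an admissible surface $\Sigma$ with*
$$-2\chi^-(\Sigma)\le\|a\|_1-m(\alpha).$$

*Proof.* Take the $\|a\|_1$ oriented triangles of $a$ and glue cancelling sides in pairs. Leave unglued exactly the sides making up $\partial a=\sum w_i\Lambda_i$. The result is an oriented surface mapping to $K$, whose boundary covers circles of $\Lambda$ positively. It has no disc components.

A component $P$ with $I$ interior vertices has $|P|+2I$ triangles. This number is at least $e(P)-2\chi^-(P)$, also when $P$ is a sphere. Sum over the components and compose with $K\to S$. ∎

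**Proposition 2.4.** *For all $\alpha\in H^+$ and $c\in\mathcal Z$,*
$$\Phi(\alpha)=\|\alpha\|+m(\alpha),\qquad c(\alpha)\le\mu(c)\|\alpha\|+m(\alpha).$$
*In particular, if $\|\alpha\|>0$ and $c(\alpha)=\Phi(\alpha)$, then $\mu(c)=1$.*

*Proof.* By continuity we may assume that $\alpha$ is rational. Write $c=c'+\delta b$ with $b$ bounded.

Let $\Sigma$ be a reduced surface with $k$ boundary components. For each of them, cut along a boundary-parallel loop based at one of its vertices. This removes $k$ polygons, none a monogon, of total weight $e(\Sigma)-k$. What remains is homeomorphic to $\Sigma$ and has $k$ boundary edges. Lemma 2.2(a), applied to $c$ and to a multiple of $c'$, gives
$$c(\Sigma)\le e(\Sigma)+\|c'\|_\infty\big(k-2\chi(\Sigma)\big)+k\|b\|_\infty.$$
Apply this to the surfaces of Lemma 2.1, divide by $n_j$, and pass to the limit. Taking the infimum over $b$ proves the stated inequality.

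By (4), it follows that $\Phi(\alpha)\le\|\alpha\|+m(\alpha)$. Conversely, $\Phi(\alpha)$ can be computed using rational cycles. Clearing denominators and applying Lemma 2.3 and (1) gives the reverse inequality. ∎

## 3. A Fatou theorem for cocycles of least norm

Use the disc model of $\mathbb H$, with origin $0$. Null sets in $\partial\mathbb H$ refer to Lebesgue measure.

Call $U\subset X$ a *conical neighbourhood* of $\eta\in\partial\mathbb H$ if, for every $\rho$, it contains all but finitely many $x$ with $d(px,[0,\eta))\le\rho$. These sets form a filter, and $x\to\eta$ denotes convergence along it. Limits in several variables are taken along the product filter.

**Theorem 3.1.** *Let $c\in\mathcal Z$ satisfy $\mu(c)=1$. There is a measurable alternating function $\bar c$ on $(\partial\mathbb H)^3$ such that, for almost every $(\eta_1,\eta_2,\eta_3)$,*
$$c(x_1,x_2,x_3)\to\bar c(\eta_1,\eta_2,\eta_3)\quad\text{as }x_i\to\eta_i.$$
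*If $\bar c=\pm\operatorname{Or}$ almost everywhere, then $c([S])=\pm V$.*

We use two classical facts; see [Zi, §§2.2 and 4.3].

* **Amenability.** For every nonempty compact metrizable $G$-space $Z$, there is a measurable equivariant map from an invariant conull subset of $\partial\mathbb H$ to the probability measures on $Z$.
* **Double ergodicity.** The action of $G$ on $\partial\mathbb H\times\partial\mathbb H$ is ergodic.

Burger and Monod [BM] used these properties to represent bounded classes on the boundary. What we need in addition is the pointwise convergence of the given cocycle.

*Proof.* **Step 1: extending $c$.** Let $\mathcal P$ be the set of antisymmetric functions $\beta:X^2\to[-1,1]$ with
$$\beta(x_1,x_2)+\beta(x_2,x_3)+\beta(x_3,x_1)=c(x_1,x_2,x_3).$$
This is a compact convex metrizable $G$-space. By (3), it contains $c(\cdot,\cdot,y)$ for each $y\in X$. Using amenability and taking barycentres, we obtain a measurable equivariant map $\xi\mapsto\beta_\xi\in\mathcal P$ on an invariant conull set $\Omega\subset\partial\mathbb H$.

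For $\xi,\xi'\in\Omega$, there is a unique function $F_{\xi\xi'}:X\to[-1,1]$ such that
$$\beta_\xi(x,y)-\beta_{\xi'}(x,y)=F_{\xi\xi'}(y)-F_{\xi\xi'}(x),\qquad \sup F_{\xi\xi'}+\inf F_{\xi\xi'}=0.$$
Extend $c$ to an alternating function on $(X\sqcup\Omega)^3$ by
$$c(x,y,\xi)=\beta_\xi(x,y),\qquad c(x,\xi,\xi')=F_{\xi\xi'}(x),$$
$$c(\xi,\xi',\xi'')=F_{\xi\xi'}(x)+F_{\xi'\xi''}(x)+F_{\xi''\xi}(x).$$
The last expression does not depend on $x$. The extension is bounded, measurable and invariant. By construction it satisfies the cocycle identity on every quadruple containing a point of $X$. Coning from a point of $X$ then gives the identity on $\Omega^4$.

Extend $c$ further to $X\sqcup\Omega\sqcup\mathbb H$ as follows. Replace each argument $z\in\mathbb H$ by its harmonic measure $\nu_z$, and integrate against the product measure. The result is again a bounded invariant alternating cocycle. It is harmonic in each $\mathbb H$-variable, and
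$$|c(x,y,z)|\le1\qquad(x,y\in X,\ z\in\mathbb H).\tag{5}$$
Let $\bar c$ be its restriction to $\Omega^3$.

The original cocycle and the cocycle $c^{\mathrm h}(x_1,x_2,x_3)=c(px_1,px_2,px_3)$ differ by the coboundary of the bounded invariant cochain
$$b(x,y)=c(x,y,py)+c(x,py,px).\tag{6}$$
Therefore $\|c^{\mathrm h}\|_\infty\ge\mu(c)=1$.

Apply the same formula to the area cocycle $A$, comparing the point $px$ with the measure $\nu_{px}$. It shows that $p^*A$ is cohomologous to $\int\operatorname{Or}\,d\nu_{px_1}d\nu_{px_2}d\nu_{px_3}$. This proves the last assertion of the theorem.

**Step 2: convergence in one variable.** Fix $z,z'\in\mathbb H$. We claim that, for almost every $\eta$,
$$c(x,z,z')\to c(\eta,z,z')\quad\text{as }x\to\eta.\tag{7}$$
Put $u_x=c(x,px,\cdot)$, a bounded harmonic function on $\mathbb H$. By (3),
$$c(x,z,z')=c(px,z,z')+u_x(z')-u_x(z).$$
The classical Fatou theorem gives $c(px,z,z')\to c(\eta,z,z')$ for almost every $\eta$. It remains to show that $u_x(z')-u_x(z)\to0$.

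Every bounded harmonic function $u$ satisfies
$$\int_{\mathbb H}|\nabla u|^2\,e^{-d(0,\cdot)}\,d\mathrm{area}<\infty.\tag{8}$$
Indeed, the energy density is conformally invariant, and $e^{-d(0,q)}\le1-|q|$. Expanding in Fourier series bounds the integral by a constant times $\sum_n|\hat u(n)|^2$.

Fix a ball $B$ containing $z$ and $z'$ in its interior. Interior estimates give a constant $C$ such that $|u(z')-u(z)|^2\le C\int_B|\nabla u|^2$ for all harmonic $u$. If $x=hx_0$ with $h\in G$, then $u_x=u_{x_0}\circ h^{-1}$, so
$$|u_x(z')-u_x(z)|^2\le C\int_{h^{-1}B}|\nabla u_{x_0}|^2.$$
The balls $h^{-1}B$ have bounded overlap. On $h^{-1}B$, the distance to $0$ is $d(0,px)+O(1)$. Since $X$ has finitely many orbits, (8) gives
$$\sum_{x\in X}|u_x(z')-u_x(z)|^2\,e^{-d(0,px)}<\infty.$$

The set of $\eta$ with $d(px,[0,\eta))\le\rho$ has measure at most $C_\rho e^{-d(0,px)}$. By Tonelli's theorem, for almost every $\eta$ and every integer $\rho$,
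$$\sum_{x:\ d(px,[0,\eta))\le\rho}|u_x(z')-u_x(z)|^2<\infty.$$
This proves (7).

**Step 3: convergence in two variables.** The function
$$(\eta,\zeta)\mapsto\sup_{z\in\mathbb H}c(\eta,\zeta,z)$$
is measurable and invariant. By double ergodicity, it is almost everywhere equal to a constant $M$. Antisymmetry and integration give $\|c^{\mathrm h}\|_\infty\le M$. Hence $M\ge1$.

Fix a countable dense subset of $\mathbb H$. By (3) and (7), for almost every $(\eta,\zeta)$ and all $z$ in this subset,
$$c(x,y,0)-c(x,y,z)=c(y,0,z)-c(x,0,z)\longrightarrow c(\eta,\zeta,0)-c(\eta,\zeta,z)$$
as $x\to\eta$ and $y\to\zeta$. With (5), this gives
$$\limsup c(x,y,0)\le c(\eta,\zeta,0)+1-c(\eta,\zeta,z).$$
Take the infimum over $z$ and use $M\ge1$. We obtain $\limsup c(x,y,0)\le c(\eta,\zeta,0)$.

Interchanging $\eta$ and $\zeta$ gives the opposite inequality for the lower limit. Hence $c(x,y,0)\to c(\eta,\zeta,0)$ for almost every pair. The theorem now follows from (3) with $0$ as the fourth point. ∎

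We next extract a finite consequence. Give the edges of $\widetilde Y$ length one, and let $B_r(v)$ denote a closed ball in $\widetilde Y$.

**Definition.** Let $r>R\ge0$ be integers. An *$(R,r)$-probe* is a triple of embedded edge paths $\lambda_1,\lambda_2,\lambda_3:[0,L]\to\widetilde Y$, with $L>R$, starting at a common vertex. We require the three sets
$$\lambda_i((0,L])\cup B_r(\lambda_i(L))$$
to be pairwise disjoint and to avoid that vertex. The probe is *positive* if its initial edges are in counterclockwise order, and *negative* otherwise. Its *targets* are the finite sets
$$T_i=p^{-1}\big(\lambda_i([R,L])\cup B_r(\lambda_i(L))\big)\subset X.$$
A cocycle $c$ is *$(R,r)$-strict* if there are a positive and a negative $(R,r)$-probe, for each of which $c<1$ on $T_1\times T_2\times T_3$.

Being $(R,r)$-strict is an open condition on $c\in\mathcal Z$.

**Corollary 3.2.** *Let $c\in\mathcal Z$ satisfy $\mu(c)=1$ and $|c([S])|<V$. Then there is an $R$ such that $c$ is $(R,r)$-strict for every $r>R$.*

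*Proof.* By Theorem 3.1, $|\bar c|\le1$ almost everywhere, and $\bar c$ is not almost everywhere equal to $\operatorname{Or}$. Since $\bar c$ is alternating, there is a counterclockwise triple $(\eta_1,\eta_2,\eta_3)$ at which $c$ has a limit smaller than $1$. Choose conical neighbourhoods $U_i$ of $\eta_i$ with $c<1$ on $U_1\times U_2\times U_3$.

Take geodesic rays in $\widetilde Y$ from one vertex to the three points $\eta_i$. Each stays within bounded distance of a hyperbolic ray. Their union contains three embedded rays $\lambda_i$, ending at the $\eta_i$, that meet only at a common initial vertex. By planarity, their initial edges are in counterclockwise order.

Choose $R$ so that $p^{-1}(\lambda_i([R,\infty)))\subset U_i$ for each $i$. Given $r$, take $L$ so large that $p^{-1}(B_r(\lambda_i(L)))\subset U_i$ and the disjointness condition holds. Truncating the rays at $L$ gives the positive probe.

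The negative probe is obtained in the same way from $\bar c\ne-\operatorname{Or}$. Use the larger of the two values of $R$. ∎

## 4. Nearly extremal surfaces are shallow

### 4.1. Normal form

Let $f:\Sigma\to S$ be a reduced surface transverse to $Y$, and put $\Gamma=f^{-1}(Y)$. The *interior vertices* of $\Gamma$ are the preimages of $o$. Each has valence $4g$, and has a sign given by the local degree of $f$. The other vertices of $\Gamma$ are the labelled points of $\partial\Sigma$, and they have valence one. The *faces* are the components of $\Sigma\setminus(\Gamma\cup\partial\Sigma)$.

The next lemma is a standard transversality argument; compare [Ga, FM, M2].

**Lemma 4.1.** *After a homotopy rel boundary:*

1. *every face is an open disc;*
2. *every edge of $\Gamma$ between interior vertices maps, up to homotopy rel endpoints, once across a petal, and its endpoints have the same sign.*

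*Proof.* Among transverse maps in the homotopy class, minimize first the number of interior vertices and then the number of components of $\Gamma$. Since $\pi_2S=0$, redefining $f$ inside a disc does not change its homotopy class.

Suppose a face is not a disc. It contains a simple closed curve that does not bound a disc in that face. The image of this curve lies in the disc $S\setminus Y$, so the curve bounds a disc in $\Sigma$. This disc contains part of $\Gamma$. Redefining $f$ on it to map into $S\setminus Y$ contradicts minimality.

Consider an edge between interior vertices, and pull back a coorientation of its petal. Comparing orientations at the endpoints shows that they have the same sign exactly when the edge runs from one end of the petal to the other.

In the remaining case, the edge returns to the same end and its endpoints have opposite signs. A disc neighbourhood of the edge then lifts to a map into a disc in $\mathbb H$ containing just one lift of $o$. Its boundary has winding number zero about that lift. We can therefore redefine $f$ on this neighbourhood to miss $o$, again contradicting minimality. ∎

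For the rest of this section, $\Sigma$ is in this normal form. Label its interior vertices by $o$.

Starting at an interior vertex, an edge path in $Y$ can be followed uniquely in $\Gamma$ until it ends or reaches $\partial\Sigma$. For a fixed path, distinct starting vertices give distinct interior endpoints, because the path can be followed backwards.

The *depth* of a vertex is its edge distance in $\Gamma$ from $\partial\Sigma$. It is infinite on closed components. Let $N_k$ be the number of vertices of depth greater than $k$.

### 4.2. Three estimates

**Lemma 4.2 (collapsing).** *If $\Sigma$ represents $n\alpha$, then $n\,\Phi_R(\alpha)\le|\Sigma|+2N_R$.*

*Proof.* At each vertex of depth between $1$ and $R$, choose an edge leading to a vertex of smaller depth. These edges form a forest. Each tree meets $\partial\Sigma$ in exactly one point, its root.

Contract each tree to its root, homotoping $f$ accordingly rel boundary. The quotient is homeomorphic to $\Sigma$, and it has a cell decomposition with $N_R$ interior vertices. Before the contraction, the corners of a lifted face projected into one closed tile. Each has moved by at most $RD$. They now project to a set of diameter at most $(2R+1)D$.

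If a face is a monogon, delete its edge. This edge is interior, and the face on its other side is not a monogon, because $\Sigma$ has no disc or sphere components. The deleted edge is a null-homotopic loop, so the enlarged face is a polygon with the same set of lifted corners as before. Repeat until there are no monogons.

Triangulate by diagonals each face with at least three sides. Bigons and degenerate triangles contribute zero to the cellular chain. We obtain a relative cycle representing $n\alpha$ that is allowed in the definition of $\Phi_R$. Its norm is at most the total weight of the faces, which is $|\Sigma|+2N_R$ by Lemma 2.2(b). ∎

Now fix $c\in\mathcal Z$ with $|c([S])|<V$, and put
$$\varepsilon=V-|c([S])|,\qquad \theta=\frac{8g}{8g+\varepsilon}<1,\qquad \sigma=\sigma_c(\Sigma)\ge0.\tag{9}$$

**Lemma 4.3 (decay).** *We have $N_0\le(\sigma+2e(\Sigma))/\varepsilon$. For $r\ge R\ge0$,*
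$$N_r\le\theta^{r-R}N_R+\sigma/\varepsilon.$$

*Proof.* Choose a centre in each face, arrange that it maps to $o^*$, and label it $o^*$. Across each edge of $\Gamma$, draw a dual arc joining face centres. The dual arcs around an interior vertex bound a $4g$-gon. Its lifted corners are those of a fundamental polygon dual to $\widetilde Y$. So it determines a cycle in $K$ representing $\pm[S]$, according to the sign of the vertex.

Fix $k\ge0$, and call a vertex *deep* if its depth exceeds $k$. Let $E_k$ be the number of edges of $\Gamma$ with exactly one deep endpoint. Their dual arcs form a graph $\Theta$. Going around a face, one passes between deep and non-deep corners an even number of times. Thus every vertex of $\Theta$ has valence at least two, and $\Theta$ has at most $E_k$ vertices.

Cut $\Sigma$ along $\Theta$. Each dual arc maps to a loop crossing $Y$ once, and such a loop is essential. The components of $\partial\Sigma$ also have essential images. Hence no piece is a monogon. By Lemma 2.2, all pieces have nonnegative slack, and the total slack is at most $\sigma+2E_k$.

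A piece $P$ containing a deep vertex is a union of dual $4g$-gons, say $N(P)$ of them. By Lemma 4.1, they all have the same sign, so $P$ represents $\pm N(P)[S]$. Lemma 2.2(a), applied to $\pm p^*A$, gives $|P|\ge VN(P)$. Hence $\sigma_c(P)\ge\varepsilon N(P)$. Summing over these pieces,
$$\varepsilon N_k\le\sigma+2E_k.$$

Since $E_0\le e(\Sigma)$, the first assertion follows. For $k\ge1$, we have $E_k\le4g(N_{k-1}-N_k)$. Therefore
$$N_k-\sigma/\varepsilon\le\theta\,(N_{k-1}-\sigma/\varepsilon),$$
and the second assertion follows by iteration. ∎

**Lemma 4.4 (probing).** *If $c$ is $(R,r)$-strict, there is a constant $C_1$, independent of $\Sigma$, such that*
$$N_R\le3N_r+C_1\sigma.$$

*Proof.* Fix the two probes, and let $L$ be the larger of their lengths. Choose $\tau>0$ such that $c\le1-\tau$ on the product of the targets of each probe.

Passing to a finite cover of constant degree preserves the conclusions of Lemma 4.1, and multiplies $N_R$, $N_r$ and $\sigma$ by the degree. By residual finiteness, we may therefore assume that every closed edge path in $\Gamma$ of length at most $2(L+r)$ is null-homotopic in $\Sigma$.

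Let $v$ have depth greater than $R$. Take the probe with the same sign as $v$, and follow the projections of its three paths from $v$. Discard $v$ if one of the paths ends at a vertex of depth greater than $r$. Following a fixed path is injective and preserves signs, so at most $3N_r$ vertices are discarded.

Suppose $v$ is not discarded. Work in the universal cover of its component, and lift $f$ so that a lift $\tilde v$ maps to the initial vertex of the probe. For each $i$ there are two cases.

* The $i$th path reaches the boundary. Since $v$ has depth greater than $R$, this happens after its first $R$ edges. We stop the path there.
* The $i$th path ends at an interior vertex of depth at most $r$. We continue it to the boundary along at most $r$ edges.

In both cases, the final point determines an element $x_i\in T_i$.

By the disjointness condition on the probe, the three paths meet only at $\tilde v$ and never return to it. Erasing loops gives an embedded tripod with the same initial edges and the same endpoints. Its diameter is at most $2(L+r)$, so it embeds in $\Sigma$.

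The sign of the probe equals the local degree of $f$ at $v$. Hence the legs of the tripod are in counterclockwise order in $\Sigma$. Thicken the tripod to a triangle $P_v$ with corners at its three feet. Then
$$\sigma_c(P_v)=1-c(x_1,x_2,x_3)\ge\tau.$$

If two tripods meet, their centres are within distance $2(L+r)$ in $\Gamma$. So each tripod meets at most $J=(4g)^{2(L+r)+1}$ tripods, counting itself. We can therefore choose at least $(N_R-3N_r)/J$ pairwise disjoint triangles $P_v$.

Cut $\Sigma$ along their sides. The cutting graph has no interior vertices. Each side has distinct endpoints, so no monogon is created. Lemma 2.2 gives
$$\tau\,(N_R-3N_r)/J\le\sigma.$$
Take $C_1=J/\tau$. ∎

### 4.3. Reduction to a finite program

**Proposition 4.5.** *Let $c\in\mathcal Z$ satisfy $|c([S])|<V$. Suppose that $c$ is $(R,r)$-strict, with $\theta^{r-R}\le1/6$. Then every $\alpha\in H^+$ with $c(\alpha)=\Phi(\alpha)$ satisfies*
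$$\Phi_R(\alpha)=\Phi(\alpha).$$

*Proof.* Lemmas 4.3 and 4.4 give
$$N_R\le\tfrac12N_R+(3/\varepsilon+C_1)\sigma.$$
Thus $2N_R\le C_2\sigma$, with $C_2$ independent of $\Sigma$.

Let $\alpha'\in H^+$ be any rational class. Take surfaces $\Sigma_j$ for $\alpha'$ from Lemma 2.1, and put them in normal form. By Proposition 2.4,
$$|\Sigma_j|/n_j\to\Phi(\alpha'),\qquad \sigma_c(\Sigma_j)/n_j\to\Phi(\alpha')-c(\alpha').$$
Lemma 4.2 now gives
$$\Phi_R(\alpha')\le\Phi(\alpha')+C_2\big(\Phi(\alpha')-c(\alpha')\big).\tag{10}$$
In particular, $\Phi_R$ is a finite seminorm on the span of $H^+$, so it is continuous there. Hence (10) holds for all $\alpha'\in H^+$. Take $\alpha'=\alpha$. ∎

In Corollary 3.2, $R$ does not depend on $r$. So every $c\in\mathcal Z$ with $\mu(c)=1$ and $|c([S])|<V$ satisfies the hypotheses of Proposition 4.5 for some $R$ and $r$.

## 5. Proofs of the main results

### 5.1. Polyhedrality and extremal surfaces

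Let $W=\partial H^+$. This is the cone of nonnegative $w\in\mathbb R^s$ for which $\sum w_i\gamma_i$ is null-homologous. For $w\in W$, define
$$\Psi(w)=\min_{\partial\alpha=w}\Phi(\alpha),\qquad \Psi_R(w)=\inf_{\partial\alpha=w}\Phi_R(\alpha).$$
The minimum exists because $\Phi([S])\ge V>0$. By (2) and Proposition 2.4,
$$\Psi(w)=4\operatorname{scl}\Big(\sum w_i\gamma_i\Big)+m(w).\tag{11}$$

Put $\mathcal Z_0=\{c\in\mathcal Z:c([S])=0\}$. For $c\in\mathcal Z_0$, the value $c(\alpha)$ depends only on $w=\partial\alpha$, and we write it as $c(w)$. The Hahn–Banach theorem, applied to 2-chains modulo 2-cycles, gives
$$\Psi(w)=\max_{c\in\mathcal Z_0}c(w).$$

Consider the set
$$\mathcal E=\Big\{c\in\mathcal Z_0:\ c(w)=\Psi(w)\text{ for some }w\in W\text{ with }\sum w_i=1\Big\}.$$
It is compact, since $\Psi$ and $(c,w)\mapsto c(w)$ are continuous.

Let $c\in\mathcal E$ be optimal for $w$, and let $\alpha$ attain $\Psi(w)$. Then $c(\alpha)=\Phi(\alpha)$. Also $\|\alpha\|=4\operatorname{scl}(\sum w_i\gamma_i)>0$, because scl is a norm on $B_1^H(G)$ [CF]. Proposition 2.4 gives $\mu(c)=1$. By Corollary 3.2, $c$ is $(R,r)$-strict for some pair with $\theta^{r-R}\le1/6$. Here $\theta=8g/(8g+V)$ is the same for all $c\in\mathcal Z_0$.

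Strictness is an open condition, so finitely many pairs $(R,r)$ suffice for all of $\mathcal E$. Let $R_0$ be the largest $R$ that occurs. Since $\Phi_R$ is nonincreasing in $R$, Proposition 4.5 and homogeneity give
$$\Psi(w)=\Psi_{R_0}(w)\qquad\text{for all }w\in W.\tag{12}$$

The right side is the least $\ell^1$-norm of a chain $a$ supported on a fixed finite set of triangles, subject to $\partial a=\sum w_i\Lambda_i$. It is therefore a piecewise rational linear function of $w$, with finitely many pieces. By (11), so is scl.

Every finite-dimensional rational subspace of $B_1^H(G)$ is supported on finitely many geodesics. Applying the conclusion to each of the finitely many choices of their orientations proves Theorem A(1).

If $w$ is rational, the finite program has a rational optimal solution $a$. Choose $n$ so that $na$ is integral. Lemma 2.3 gives a surface with boundary degrees $nw$ and
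$$-2\chi^-(\Sigma)\le n\big(\Psi(w)-m(w)\big)=4n\operatorname{scl}\Big(\sum w_i\gamma_i\Big).$$
After discarding closed components, this is an extremal surface. This proves Theorem A(2). ∎

### 5.2. The algorithm

Use the hyperbolic structure given by the regular $4g$-gon, a geodesic rose, and base points with algebraic coordinates. Then $K$, the probes and the programs $\Psi_k$ can all be constructed effectively. Given a nonzero rational $w\in W$, it suffices to find an $R$ with $\Psi_R(w)=\Psi(w)$.

We first obtain an explicit error bound. For $c\in\mathcal Z_0$, Lemma 4.3 gives
$$N_k\le2\big(\theta^ke(\Sigma)+\sigma\big)/V.$$
Arguing as for (10), we get
$$\Phi_k(\alpha)\le\Phi(\alpha)+\tfrac4V\theta^km(\alpha)+\tfrac4V\big(\Phi(\alpha)-c(\alpha)\big)$$
on $H^+$. Choosing $\alpha$ and $c$ optimal for $w$ yields
$$\Psi_k(w)-\tfrac4V\theta^km(w)\le\Psi(w)\le\Psi_k(w).\tag{13}$$

Fix rational chains $a_S$ and $a_w$ such that $a_S$ is a cycle representing $[S]$ and $\partial a_w=\sum w_i\Lambda_i$. Work in the compact cube of 2-cochains on $K$ bounded by $1$. By (13), the nonempty set $\mathcal E_w=\{c\in\mathcal Z_0:c(w)=\Psi(w)\}$ is defined by the following computable list of closed conditions:

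* the cocycle identities;
* $c(a_S)=0$;
* $c(a_w)\ge\Psi_k(w)-\frac4V\theta^km(w)$, for $k=0,1,2,\dots$

Each is a rational linear condition on finitely many coordinates.

Also list all pairs consisting of a positive and a negative $(R,r)$-probe with $\theta^{r-R}\le1/6$. Each pair defines an open subset of the cube, by the finitely many inequalities $c<1$ on its targets. By §5.1, these open sets cover $\mathcal E_w$.

For $j=1,2,\dots$, test whether the first $j$ open sets cover the set defined by the first $j$ closed conditions. This is a decidable question about finitely many rational linear inequalities. By compactness, the answer is eventually yes.

At that stage, let $R$ be the largest first parameter among the probe pairs used. An element of $\mathcal E_w$ lies in one of these open sets, so Proposition 4.5 gives $\Psi(w)=\Psi_R(w)$. Solve this program and glue the triangles as in Lemma 2.3. This proves Theorem A(3). ∎

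### 5.3. Proof of Theorem B

We use Marchand's duality theorem [M1, Theorem B]. For loops $\gamma$ in a countable CW-complex $Z$ and $\alpha\in H_2(Z,\gamma;\mathbb R)$, it states that
$$\|\alpha\|=\sup\{\langle u,\alpha\rangle:\ u\in H_b^2(Z;\mathbb R),\ \|u\|_\infty\le1\}.\tag{14}$$

Up to homotopy, any finite collection of loops in $S$ factors through a collection of primitive geodesics with distinct images. The induced map on relative homology respects the pairing in (14), so it preserves the seminorm. We may therefore use the setting of §2 and take a rational $\alpha\in H^+$ with $\|\alpha\|>0$.

Choose $c\in\mathcal Z$ with $c(\alpha)=\Phi(\alpha)$. Proposition 2.4 gives $\mu(c)=1$. Lemma 2.2(a) gives $|c([S])|\le V$.

If $|c([S])|<V$, Corollary 3.2 and Proposition 4.5 give an $R$ such that
$$\|\alpha\|=\Phi_R(\alpha)-m(\alpha)\in\mathbb Q.$$

Otherwise, after reversing the orientation of $S$ if necessary, $c([S])=V$. For $t\ge0$ we then have
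$$\|\alpha+t[S]\|=\|\alpha\|+tV.\tag{15}$$
The lower bound comes from evaluating $c$ and using Proposition 2.4. The upper bound is the triangle inequality.

By Calegari's immersion theorem [C3, Theorem C], a multiple of every null-homologous rational geodesic chain in $S$ bounds an orientation-preserving immersed surface. Hence a positive multiple of $\alpha+t[S]$ is represented by such an immersion, for some $t\in\mathbb Q$. By adding copies of $S$, we may take $t\ge0$. Such an immersion attains the infimum in (1) [M1, Theorem E]. Thus $\|\alpha+t[S]\|$ is rational, and by (15) so is $\|\alpha\|$. ∎

### 5.4. Proof of Corollary C

If $E_0$ is a normal subgroup of finite index in a group $E$, and $h\in E_0$, the index formula [C1, Corollary 2.81] states that
$$\operatorname{scl}_E(h)=\frac1{[E:E_0]}\operatorname{scl}_{E_0}\Big(\sum_{t\in E/E_0}tht^{-1}\Big).$$
By homogeneity, it suffices to find a finite-index normal subgroup in which scl is rational on all null-homologous rational chains. Part (1) therefore follows from Theorem A.

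For (2), if the base orbifold is not hyperbolic, the group is virtually solvable and scl vanishes. Otherwise, a finite regular cover is an oriented circle bundle $M\to S$ over a closed oriented hyperbolic surface.

Let $\hat\gamma$ be a collection of loops in $M$, with projection $\gamma$. The surjection $\pi_1M\to G$ has amenable kernel, so it induces an isometric isomorphism on bounded cohomology [Gr]. By (14), the map
$$H_2(M,\hat\gamma;\mathbb R)\to H_2(S,\gamma;\mathbb R)$$
preserves seminorms.

Now apply (2) in $M$ to a null-homologous chain with rational coefficient vector $w$. Four times its scl is the infimum of $\|\cdot\|$ over a nonempty rational affine subspace of the line $\partial^{-1}(w)\subset H_2(S,\gamma;\mathbb R)$. If this subspace is a point, the infimum is rational by Theorem B. If it is the whole line, the infimum is rational by Theorem A. ∎
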